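\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}

\newcommand{\C}{\mathfrak{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Homeo}{\operatorname{Homeo}(\mathfrak{C})}
\newcommand{\set}[2]{\{\,#1\mid#2\,\}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{introA}{Theorem~\ref{thm:branch}}
\newtheorem*{introB}{Theorem~\ref{thm:simple}}
\newtheorem*{introC}{Theorem~\ref{thm:many}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{qu}{Question}

\title{Commensurated subgroups and simple completions\\ of Thompson's group~$V$}
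\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the topologically simple locally compact groups that contain Thompson's group~$V$ as a dense subgroup. Each is the closure of~$V$ in a group of almost automorphisms of a tree defined by finitely many local patterns, so there are only countably many. Using type systems, we also show that a proper subgroup of~$V$ is commensurated precisely when it is commensurable with the product of its copies in the two halves of Cantor space. Finally, we use an infinite type system to construct continuum many pairwise non-commensurable commensurated subgroups of~$V$.
\end{abstract}

\section*{Introduction}

This article concerns the ways in which Thompson's group~$V$ can sit densely in a locally compact group. By a \emph{completion} of~$V$ we mean a totally disconnected locally compact group that contains~$V$ as a dense subgroup. Two completions are \emph{equivalent} if some isomorphism of topological groups between them is the identity on~$V$. The algebraic counterpart of a completion is a \emph{commensurated} subgroup, that is, a subgroup commensurable with each of its conjugates. A compact open subgroup of a completion meets~$V$ in a proper commensurated subgroup, and every proper commensurated subgroup arises in this way~\cite{Sch80}.

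For arithmetic groups, the determination of the commensurated subgroups is the Margulis--Zimmer problem, studied by Shalom and Willis~\cite{SW13}. Le Boudec and Wesolek~\cite{LBW19} took up the same problem for Thompson's groups. They proved that the commensurated subgroups of~$F$ are normal and that the proper ones of~$T$ are finite. The group~$V$ behaves differently, since it is dense in Neretin's group of almost automorphisms of the binary tree~\cite{Ner92}. They showed that its proper commensurated subgroups are locally finite, but did not determine them. Lederle~\cite{Led20} then constructed infinitely many further completions of~$V$, realising every finite local prime content. Caprace and Le Boudec~\cite{CLB23} proved general results on the completions of finitely generated groups with micro-supported actions. As far as we know, there has been no description of an arbitrary simple completion of~$V$, and neither the simple completions nor the commensurated subgroups have been counted.

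Our approach comes from the type systems that Belk, Bleak, Quick and Skipper~\cite{BBQS22} introduced to construct maximal subgroups of~$V$. They label the cones of Cantor space~$\C$ and study the subgroup that respects the labels. We start from a commensurated subgroup and label each cone by what the subgroup looks like inside it. Commensuration forces every element of~$V$ to respect all but finitely many labels, and it follows that there are only finitely many types. We use this principle first to find an invariant tree and then to describe the action on that tree.

The trees that occur are \emph{hierarchies}: nested families of clopen sets consisting of~$\C$ and the rescaled copies of finitely many shapes (Definition~\ref{def:hierarchy}). For $\Lambda\leq V$, write $\Lambda_0$ and~$\Lambda_1$ for the copies of~$\Lambda$ supported in the two halves of~$\C$.

\begin{introA}
A proper subgroup~$\Lambda$ of~$V$ is commensurated if and only if it is commensurable with $\Lambda_0\times\Lambda_1$. When this holds, a subgroup of finite index in~$\Lambda$ preserves a hierarchy.
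\end{introA}

A \emph{pattern system}~$\Pi$ consists of a hierarchy and a finite groupoid of permitted local actions on it (Definition~\ref{def:pattern}). The almost automorphisms whose local actions are permitted at all but finitely many vertices form a locally compact group~$N(\Pi)$ containing~$V$. Let $V(\Pi)$ be the closure of~$V$ in this group. Our main result is the following.

\begin{introB}
Every group~$V(\Pi)$ is topologically simple. Every non-discrete completion of~$V$ has a largest proper closed normal subgroup, and the quotient by it is equivalent to a non-discrete group~$V(\Pi)$. Hence the topologically simple locally compact groups containing~$V$ as a dense subgroup are, up to equivalence, precisely the groups~$V(\Pi)$, and there are countably many of them.
\end{introB}

No list by finite data can cover the completions that are not simple, as an infinite type system shows.

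\begin{introC}
The group~$V$ has continuum many pairwise non-commensurable commensurated subgroups. Consequently it has continuum many pairwise inequivalent completions.
\end{introC}

Several ideas in the proofs are borrowed. Proposition~\ref{prop:orbits} is close to results of~\cite{CLB23}, though we prove it directly. The selection of non-crossing sets in Section~\ref{sec:hier} adapts the method of structure trees~\cite{DD89}, in the form with crossing numbers given by Kr\"on~\cite{Kro10}. The passage from branching to patterns in Section~\ref{sec:simple} is modelled on the corresponding argument for regular branch groups~\cite{Gri05,Sun07}. Some questions that remain are collected in Section~\ref{sec:questions}.

\section{Background}

Let $\C=\{0,1\}^{\mathbb N}$ and let $\Omega$ be the set of finite binary words, called \emph{addresses}. The empty address is~$\varepsilon$. The set $\alpha\C$ is a \emph{cone} of \emph{length}~$|\alpha|$. Groups act on the right, and $g^h=h^{-1}gh$. If a homeomorphism~$g$ is given on~$\alpha\C$ by the prefix replacement $\alpha w\mapsto\beta w$, we write $\alpha^g=\beta$. The group~$V$ consists of the homeomorphisms~$g$ for which $\alpha^g$ is defined for all but finitely many~$\alpha$.

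We use the following standard facts (see~\cite{CFP96}). The group~$V$ is infinite, simple and finitely generated. It is transitive on the ordered partitions of~$\C$ into any given number of non-empty clopen sets. If the cones $\alpha_i\C$ are disjoint and do not cover~$\C$, and the same is true of the cones $\beta_i\C$, where $1\leq i\leq r$, then some $g\in V$ has $\alpha_i^g=\beta_i$ for all~$i$.

From now on, clopen sets are non-empty. We write $V(X)$ for the subgroup of elements supported in the clopen set~$X$. The stabilizers of clopen sets generate a Polish group topology on $\Homeo$. A subgroup has compact closure if and only if its orbits on clopen sets are finite.

\subsection{Copies and sections}

For subgroups $G$ and~$H$, write $G\lesssim H$ if $G\cap H$ has finite index in~$G$. Write $G\approx H$ if they are commensurable, that is, if $G\lesssim H\lesssim G$.

The \emph{copy} $g_\alpha$ of a homeomorphism~$g$ sends $\alpha w$ to $\alpha(w^g)$ and is trivial outside~$\alpha\C$. If $g$ preserves~$\alpha\C$, its \emph{section} $g|_\alpha$ is the homeomorphism whose copy agrees with~$g$ on~$\alpha\C$. For a group~$G$ of homeomorphisms, put
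\[
G_\alpha=\set{g_\alpha}{g\in G},\qquad
G[\alpha]=\set{g}{g_\alpha\in G},\qquad
G|_\alpha=\set{g|_\alpha}{g\in G\text{ preserves }\alpha\C}.
\]
Note that $G[\alpha]$ is normal in~$G|_\alpha$, and that all three operations preserve~$\lesssim$.

\begin{lemma}\label{lem:sections}
Let $G$ be commensurated in~$V$ and let $\alpha,\beta$ be non-empty addresses. Then $G[\alpha]$ is commensurated, $G[\alpha]\approx G[\beta]$ and $G|_\alpha\approx G|_\beta$.
\end{lemma}

\begin{proof}
For $v\in V$ we have $G[\alpha]^v=G^{v_\alpha}[\alpha]\approx G[\alpha]$. If $\alpha^v=\beta$, then $G[\alpha]=G^v[\beta]$ and $G|_\alpha=G^v|_\beta$.
\end{proof}

\subsection{Types}

The \emph{hull} of a clopen set~$X$ is the smallest cone containing it. Let $h(X)$ be the length of the hull, and let $e(X)$ be the least~$k$ such that $X$ is a union of cones of length~$k$. The \emph{width} of~$X$ is $e(X)-h(X)$.

Following~\cite{BBQS22}, an equivalence relation~$\sim$ on~$\Omega$ is \emph{coherent} if $\alpha\sim\beta$ implies $\alpha0\sim\beta0$ and $\alpha1\sim\beta1$. Its classes form a \emph{type system} if the converse also holds. An element $g\in V$ \emph{fixes the parts} of~$\sim$ if $\alpha^g\sim\alpha$ for all but finitely many~$\alpha$. It follows from \cite[Section~3]{BBQS22} that a coherent relation whose parts are fixed by all of~$V$ reduces to the type system with a single type. We need a uniform version of this fact.

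\begin{defn}
A function~$f$ on the clopen sets is \emph{almost invariant} if, for each $g\in V$, we have $f(X^g)=f(X)$ whenever $h(X)$ is sufficiently large. A family~$\F$ of clopen sets has \emph{finite type} if its indicator function is almost invariant and, for each~$k$, only finitely many $X\in\F$ have $h(X)<k$.
\end{defn}

If $\F$ has finite type, then $\F^g$ and~$\F$ differ by finitely many members for every $g\in V$.

\begin{lemma}\label{lem:types}
\leavevmode
\begin{enumerate}
\item If $f$ is almost invariant, there is $n\geq1$ such that $f(\gamma X)=f(X)$ for every address~$\gamma$ and every clopen set~$X$ with $h(X)\geq n$.
\item If $\F$ has finite type, there is $n\geq1$ such that the members~$X$ of~$\F$ with $h(X)\geq n$ are precisely the sets~$\gamma W$, where $\gamma\in\Omega$ and $W$ is one of the finitely many members with $h(W)=n$. In particular, the members of~$\F$ have bounded width.
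\end{enumerate}
\end{lemma}

\begin{proof}
Put $\alpha\sim\beta$ if $f(\alpha Y)=f(\beta Y)$ for all clopen sets~$Y$. This relation is coherent, and every element of~$V$ fixes its parts. For each pair of letters $x,y$, choose $g\in V$ with $y^g=xy$. These four elements show that there is $n\geq1$ with $x\alpha\sim\alpha$ for both letters~$x$ whenever $|\alpha|\geq n$. By induction, $\gamma\alpha\sim\alpha$ for all~$\gamma$ and all such~$\alpha$. This proves~(i), and (ii) is the case of an indicator function.
\end{proof}

\section{Orbits of clopen sets}

Our first step is to show that a proper commensurated subgroup has compact closure in $\Homeo$.

\begin{prop}\label{prop:orbits}
Let $\Lambda$ be a proper commensurated subgroup of~$V$. Each clopen set is preserved by an intersection of finitely many conjugates of~$\Lambda$. In particular, the orbits of~$\Lambda$ on clopen sets are finite.
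\end{prop}

\begin{proof}
Call a subset of~$\C$ \emph{anchored} if it is preserved by such an intersection. Finite unions and $V$-translates of anchored sets are anchored.

For $g\in V$, let $Z(g)$ be the closed set of points~$x$ such that no element of~$\Lambda$ agrees with~$g$ on a neighbourhood of~$x$. For $\lambda\in\Lambda$ we have $Z(g\lambda)=Z(g)$ and $Z(\lambda g)=Z(g)^{\lambda^{-1}}$. Hence $\Lambda\cap g\Lambda g^{-1}$ preserves~$Z(g)$, and so $Z(g)$ is anchored.

We claim that the sets~$Z(g)$ cover~$\C$. Suppose that $x$ lies in none of them, and let $H$ be the group of elements of~$V$ that are trivial near~$x$. Then $V=H\Lambda$, and taking inverses gives $V=\Lambda H$. Let $S$ be a finite symmetric generating set for~$V$. Since $\Lambda$ is commensurated, $\Lambda S\Lambda$ is a finite union of cosets~$\Lambda h_i$, and we may take $h_i\in H$. The~$h_i$ all lie in~$V(X)$ for some clopen set $X\neq\C$. Thus $S\Lambda V(X)\subseteq\Lambda V(X)$, so $\Lambda V(X)=V$.

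It follows that $V(X)$ is transitive on $\Lambda\backslash V$. So are its conjugates $V(00\C)$, $V(01\C)$ and $V(1\C)$. The centralizer of a transitive permutation group is semiregular, and so it has no proper transitive subgroup. Hence $V(00\C)$ and $V(01\C)$ both induce the whole centralizer of $V(1\C)$. This is impossible, because $V$ is simple and therefore acts faithfully on $\Lambda\backslash V$. The claim follows.

Whether $x\in Z(g)$ depends only on the germ of~$g$ at~$x$. Every germ of~$V$ is the germ of an element that is trivial on some cone, and for such an element $Z(g)$ misses that cone. By Baire's theorem there is therefore an anchored set~$Z$ that contains one cone and misses another. Let $X\neq\C$ be clopen and let $x\in X$. Transitivity on partitions into three sets gives $v\in V$ such that $Z^v$ is contained in~$X$ and is a neighbourhood of~$x$. By compactness, $X$ is a finite union of translates of~$Z$, so it is anchored.
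\end{proof}

\section{Invariant hierarchies}\label{sec:hier}

Two sets $A$ and~$B$ \emph{cross} if $A\cap B$, $A\setminus B$ and $B\setminus A$ are all non-empty.

\begin{defn}\label{def:hierarchy}
A \emph{hierarchy of order~$n\geq1$} is a family
\[
\T=\{\C\}\cup\set{\gamma W}{\gamma\in\Omega,\ W\in\W},
\]
where $\W$ is a finite set of clopen sets with $h(W)=n$, such that no two members of~$\T$ cross and $\T$ is a basis for the topology of~$\C$. The sets in~$\W$ are the \emph{shapes} of~$\T$.
\end{defn}

The \emph{level} of $B\in\T$ is the number of members that strictly contain it. By compactness, the maximal members strictly inside~$B$ form a finite partition of~$B$. Thus $\T$ is a locally finite rooted tree with boundary~$\C$, and each level is a finite partition of~$\C$. Write $\T_B$ for the subtree of members contained in~$B$. Each $B\neq\C$ is uniquely of the form $\gamma W$ with $W\in\W$, and then $\T_B=\gamma\T_W$. If $n'\geq n$, discarding the members $B\neq\C$ with $h(B)<n'$ leaves a hierarchy of order~$n'$.

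For a family~$\F$, let $w_\F(X)$ be the number of its members that cross~$X$. Two clopen sets $X$ and~$Y$ that cross have nested hulls, and
\begin{equation}\label{eq:cross}
h(Y)<e(X),\qquad h(X)<e(Y).
\end{equation}
This has two consequences. First, if $\F$ has finite type then $w_\F$ is finite and almost invariant. Indeed, the finitely many members by which $\F$ and~$\F^g$ differ cross no set~$X$ with $h(X)$ large. Second, if $X$ and~$Y$ cross and both have width at most~$c$, then $|h(X)-h(Y)|<c$. So a set of width at most~$c$ is crossed by a number of such sets that is bounded in terms of~$c$.

The next lemma is standard in the theory of structure trees.

\begin{lemma}\label{lem:uncross}
Suppose that the clopen sets $A$ and~$B$ cross, and let $\{C,D\}$ be either $\{A\cap B,A\cup B\}$ or $\{A\setminus B,B\setminus A\}$. If $\F$ has finite type, then
\[
w_\F(C)+w_\F(D)\leq w_\F(A)+w_\F(B),
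\]
and the inequality is strict if $B\in\F$.
\end{lemma}

\begin{proof}
Add a point~$\infty$ to~$\C$, and call a clopen set and its complement in $\C\cup\{\infty\}$ its \emph{sides}. Two sets fail to cross precisely when a side of one lies in a side of the other. The four intersections of a side of~$A$ with a side of~$B$ are the \emph{corners}. They are non-empty, and $C$ and~$D$ have opposite corners as sides.

Let $F\in\F$. If a side of~$F$ lies in a side of~$A$, then it misses one of any two opposite corners, so $F$ crosses at most one of $C$ and~$D$. The same holds with $B$ in place of~$A$. Now suppose that one side of~$F$ lies in a side of~$A$ and one lies in a side of~$B$. These are the same side of~$F$, since otherwise some corner would be empty. That side lies in a corner, so $F$ crosses neither $C$ nor~$D$. Summing over~$F$ gives the inequality. Finally, $B$ crosses~$A$ but crosses neither $C$ nor~$D$.
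\end{proof}

\begin{thm}\label{thm:hierarchy}
Let $\Lambda$ be a proper commensurated subgroup of~$V$. There are a hierarchy~$\T$ and finitely many clopen sets such that every element of~$\Lambda$ preserving each of these sets preserves~$\T$.
\end{thm}

\begin{proof}
Let $\F$ be the family of all $\Lambda$-translates of cones. We first show that $\F$ has finite type. By Proposition~\ref{prop:orbits}, the translates of the cones of length~$k$ generate a finite $\Lambda$-invariant partition. All but finitely many cones lie in a part of it, and the translates~$X$ of such cones have $h(X)\geq k$. The other cones have finitely many translates in total. Next, for $g\in V$ write $\Lambda g\Lambda$ as a finite union of cosets~$g_i\Lambda$. If every $\alpha^{g_i}$ is defined, then $(\alpha\C)^{\lambda g}\in\F$ for all $\lambda\in\Lambda$. Hence $g$ maps all but finitely many members of~$\F$ into~$\F$. The same holds for~$g^{-1}$, so $\F$ has finite type.

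By Lemma~\ref{lem:types}, the members of~$\F$ have bounded width. Hence there is~$m$ such that $w_\F(X)\leq m$ for every cone~$X$. Let
\[
\G=\set{X}{X\text{ is clopen and }w_\F(X)\leq m}.
\]
If $X$ has positive width, some cone of length $e(X)-1$ meets both $X$ and its complement. The cones containing it of lengths $h(X)+1,\dots,e(X)-1$ all cross~$X$. So every member of~$\G$ has width at most $c=m+1$. Since $w_\F$ is almost invariant, $\G$ has finite type. Moreover, $\G$ contains the cones and $w_\G$ is bounded on~$\G$.

Put $\kappa(X)=(w_\F(X),w_\G(X))$ and order these pairs lexicographically. For $A\in\G$, let $A^+$ be the union of~$A$ and the members of~$\G$ that cross it. Then $h(A^+)\geq h(A)-c$. Say that $A\in\G$ is \emph{tight at} a point $x\in A$ if $\kappa(A)\leq\kappa(C)$ for every clopen set~$C$ with $x\in C\subseteq A^+$. Let $\T_1$ be the family of sets that are tight at some point.

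The family~$\T_1$ is $\Lambda$-invariant, since it is defined in terms of~$\F$ alone. It has finite type, because $\kappa$ is almost invariant and, for each $g\in V$, we have $(A^g)^+=(A^+)^g$ for all but finitely many $A\in\G$.

We show that no two members of~$\T_1$ cross. Suppose that $A$ is tight at~$x$, that $B$ is tight at~$y$, and that they cross. Define
\[
(C,D)=\begin{cases}
(A\cap B,\ A\cup B)&\text{if }x\in B,\\
(A\cup B,\ A\cap B)&\text{if }x\notin B\text{ and }y\in A,\\
(A\setminus B,\ B\setminus A)&\text{otherwise.}
\end{cases}
\]
Then $x\in C\subseteq A^+$ and $y\in D\subseteq B^+$, so $\kappa(C)\geq\kappa(A)$ and $\kappa(D)\geq\kappa(B)$. Lemma~\ref{lem:uncross} for~$\F$ forces $w_\F(C)=w_\F(A)$ and $w_\F(D)=w_\F(B)$. Hence $w_\G(C)\geq w_\G(A)$ and $w_\G(D)\geq w_\G(B)$. This contradicts the strict inequality of Lemma~\ref{lem:uncross} for~$\G$.

Next we show that $\T_1$ is a basis. Fix $x\in\C$, and let $\kappa_k$ be the least value of $\kappa(C)$ over the clopen sets~$C$ with $x\in C$ and $h(C)\geq k$. Comparison with a cone shows that every minimizer lies in~$\G$. So the non-decreasing sequence~$(\kappa_k)$ takes finitely many values, and it is constant from some~$k_0$ onwards. If $k\geq k_0+c$ and $A$ is a minimizer for~$\kappa_k$, then $h(A^+)\geq k_0$. Thus $A$ is tight at~$x$.

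By Lemma~\ref{lem:types}, for a suitable~$n$ the family $\T=\{\C\}\cup\set{A\in\T_1}{h(A)\geq n}$ is a hierarchy. An element of~$\Lambda$ that preserves each of the finitely many remaining members of~$\T_1$ preserves~$\T$.
\end{proof}

\section{The structure of commensurated subgroups}

We now show that a proper commensurated subgroup acts on the two halves of~$\C$ independently, up to finite index. A hierarchy supplies the measure of complexity that we need for an induction.

Until the proof of Theorem~\ref{thm:branch}, fix a hierarchy~$\T$ and let $E$ be its stabilizer in~$V$. The group~$E$ preserves the levels of~$\T$, so its orbits on clopen sets are finite. The group $E|_\alpha$ also has finite orbits, and it preserves the family $\set{X}{\alpha X\in\T}$, which differs from~$\T$ by finitely many members. Hence
\begin{equation}\label{eq:E}
G\lesssim E\quad\Longrightarrow\quad G|_\alpha\lesssim E.
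\end{equation}
Fix $k\geq1$ such that every cone of length~$k$ lies in a member of level~$1$. The \emph{depth} $\delta(g)$ of $g\in E$ is the least $m\geq1$ such that $g$ is a prefix replacement on the hull of every member of level~$m$. The same is then true at all later levels.

\begin{lemma}\label{lem:depth}
\leavevmode
\begin{enumerate}
\item The elements of~$E$ of depth at most~$m$ form a finite subgroup.
\item Let $g\in E$ have $\delta(g)\geq2$ and preserve a cone~$\alpha\C$ of length~$k$. If $g|_\alpha\in E$, then $\delta(g|_\alpha)<\delta(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) An element of depth at most~$m$ maps the hull of each member~$A$ of level~$m$ onto the hull of~$A^g$ by a prefix replacement. This property is closed under products and inverses, and such an element is determined by how it permutes level~$m$.

(ii) Let $A$ have level $m=\delta(g)-1$. The member $\alpha A$ lies strictly inside $\alpha A'$ for each of the $m-1$ members $A'\neq\C$ that strictly contain~$A$. It also lies strictly inside~$\C$ and the member of level~$1$ containing~$\alpha\C$. So its level is at least~$\delta(g)$. Thus $g$ is a prefix replacement on the hull of~$\alpha A$, and $g|_\alpha$ is one on the hull of~$A$.
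\end{proof}

\begin{lemma}\label{lem:descent}
Let $G\leq E$, let $G'$ have finite index in~$G$, and let $\pi$ be a homomorphism defined on~$G$. Suppose that, for every $y\in G'$ with $\delta(y)\geq2$, the element $\pi(y)$ is a product of images of elements of~$G$ of depth less than~$\delta(y)$. Then $\pi(G)$ is finite.
\end{lemma}

\begin{proof}
Write $G=RG'$ with $R$ finite, and let $c$ be the greatest depth of an element of~$R$. If $g=ry$ has depth greater than~$c$, then $\delta(y)=\delta(g)$ by Lemma~\ref{lem:depth}(i). So $\pi(g)$ is a product of images of elements of smaller depth. By induction, $\pi(G)$ is the image of the finite group of elements of~$G$ of depth at most~$c$.
\end{proof}

\begin{lemma}\label{lem:small}
Let $J\lesssim E$ be commensurated in~$V$, and suppose that $J[0]\approx J$. Then $J|_0\approx J$.
\end{lemma}

\begin{proof}
Put $Q=J|_0$ and let $\pi\colon Q\to Q/J[0]$ be the quotient map. It suffices to show that the image of~$\pi$ is finite.

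For $j$ in a subgroup of finite index in~$J$, we can write $j=y_0z_1$, and the copy $j_0=y_{00}z_{01}$ lies in~$J$. If $\alpha$ is any address, some $v\in V$ has $(00)^v=0\alpha$ and $(01)^v=10$. Since $J^v\approx J$, we have $(j_0)^v=y_{0\alpha}z_{10}\in J$ for $j$ in a smaller subgroup of finite index. Impose this for $\alpha=\varepsilon$ and for all~$\alpha$ of length~$k$. Then
\[
(y_\alpha y^{-1})_0=(y_{0\alpha}z_{10})(y_0z_{10})^{-1}\in J .
\]
Using~\eqref{eq:E}, we obtain a subgroup $G\leq Q\cap E$ of finite index in~$Q$ such that
\[
y_\alpha\in Q\quad\text{and}\quad\pi(y_\alpha)=\pi(y)\qquad\text{whenever $y\in G$ and $|\alpha|=k$.}
\]

By Lemma~\ref{lem:sections}, $Q|_\alpha\leq J|_{0\alpha}\approx Q$. Hence the elements of~$G$ that preserve every cone of length~$k$, and whose sections there all lie in~$G$, form a subgroup~$G'$ of finite index. An element $y\in G'$ is the product of the copies $(y|_\alpha)_\alpha$ with $|\alpha|=k$. Therefore $\pi(y)=\prod_\alpha\pi(y|_\alpha)$. By Lemmas~\ref{lem:depth}(ii) and~\ref{lem:descent}, $\pi(G)$ is finite, and so is $\pi(Q)$.
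\end{proof}

\begin{lemma}\label{lem:general}
Let $\Lambda\lesssim E$ be commensurated in~$V$. Then $\Lambda|_0\approx\Lambda[0]$.
\end{lemma}

\begin{proof}
Put $J=\Lambda[0]$. By Lemma~\ref{lem:sections} and~\eqref{eq:E}, $J$ is commensurated, $J\lesssim E$ and $J[0]=\Lambda[00]\approx J$. So $J|_0\approx J$ by Lemma~\ref{lem:small}.

Let $\Lambda'$ be the subgroup of~$\Lambda$ that preserves $0\C$ and $11\C$, and put $P=\Lambda'|_0\approx\Lambda|_0$. The sections at~$0$ of the elements of~$\Lambda'$ that are trivial on~$11\C$ form a normal subgroup~$M$ of~$P$. If $t\in V$ maps the addresses $0,10,11$ to $00,01,1$, then $M=(\Lambda^t[0])|_0$. Hence $M\approx J|_0\approx J$, and it remains to show that $P/M$ is finite.

Choose an address~$\gamma$ of length~$k$ and an element $v\in V$ with $0^v=0\gamma$ and $(11)^v=11$. Let $\Lambda''$ consist of the elements $\lambda\in\Lambda'$ that preserve $0\gamma\C$ and satisfy
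\[
v\lambda v^{-1}\in\Lambda,\qquad\lambda|_0\in E,\qquad\lambda|_{0\gamma}\in E.
\]
This subgroup has finite index in~$\Lambda$. Let $\lambda\in\Lambda''$ and $y=\lambda|_0$. The element $\lambda^{-1}v\lambda v^{-1}$ of~$\Lambda$ is trivial on~$11\C$ and preserves~$0\C$, where its section is $y^{-1}(y|_\gamma)$. Thus $y|_\gamma\in yM$, and in particular $y|_\gamma\in P\cap E$. By Lemma~\ref{lem:depth}(ii), we may apply Lemma~\ref{lem:descent} to $G=P\cap E$ and $G'=\Lambda''|_0$. The image of~$G$ in $P/M$ is therefore finite. Since $G$ has finite index in~$P$, the result follows.
\end{proof}

\begin{thm}\label{thm:branch}
A proper subgroup~$\Lambda$ of~$V$ is commensurated if and only if it is commensurable with $\Lambda_0\times\Lambda_1$. When this holds, a subgroup of finite index in~$\Lambda$ preserves a hierarchy.
\end{thm}

\begin{proof}
Suppose that $\Lambda\approx\Lambda_0\times\Lambda_1$. By induction, $\Lambda\approx\prod_i\Lambda_{\alpha_i}$ for every partition of~$\C$ into cones~$\alpha_i\C$. Each element of~$V$ conjugates one such product to another, so $\Lambda$ is commensurated.

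Conversely, let $\Lambda$ be proper and commensurated. By Proposition~\ref{prop:orbits} and Theorem~\ref{thm:hierarchy}, we have $\Lambda\lesssim E$ for the stabilizer~$E$ of some hierarchy. Put $J=\Lambda[0]$. We have
\[
\Lambda[0]_0\times\Lambda[1]_1\leq\Lambda\lesssim(\Lambda|_0)_0\times(\Lambda|_1)_1 .
\]
By Lemmas~\ref{lem:sections} and~\ref{lem:general}, both outer groups are commensurable with $J_0\times J_1$. Hence $\Lambda\approx J_0\times J_1$. The same argument applies to~$J$, and since $J[0]\approx J$ it gives $J\approx J_0\times J_1$. Thus $\Lambda\approx J$, and so $\Lambda\approx\Lambda_0\times\Lambda_1$.
\end{proof}

\section{Classification of the simple completions}\label{sec:simple}

\subsection{Pattern systems}

Let $\T$ be a hierarchy with set of shapes~$\W$. Suppose that a homeomorphism~$u$ carries $\T_B$ onto~$\T_{B'}$, where $B=\gamma W$ and $B'=\gamma'W'$ with $W,W'\in\W$. Deleting the prefixes $\gamma$ and~$\gamma'$ gives an isomorphism
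\[
\sigma(u,B)\colon\T_W\to\T_{W'},
\]
which we call the \emph{state} of~$u$ at~$B$. States satisfy $\sigma(uu',B)=\sigma(u,B)\,\sigma(u',B^u)$. The state of an element of~$V$ is defined and is an identity map at all but finitely many members of~$\T$.

\begin{defn}\label{def:pattern}
Fix $d\geq1$. The \emph{pattern} of an isomorphism $\T_W\to\T_{W'}$ is its restriction to the members at most~$d$ levels below~$W$. The pattern of~$u$ at~$B$ is the pattern of its state. A \emph{pattern system} consists of a hierarchy~$\T$, an integer~$d$, and a set~$\Pi$ of patterns that contains the identity patterns and is closed under composition and inversion.

Let $N(\Pi)$ be the set of homeomorphisms whose pattern is defined and lies in~$\Pi$ at all but finitely many members of~$\T$. Let $O(\Pi)$ be the group of homeomorphisms that preserve~$\T$ and have pattern in~$\Pi$ at every member other than~$\C$.
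\end{defn}

A pattern system is specified by finitely many data. The group $O(\Pi)$ is a compact subgroup of $\Homeo$.

\begin{lemma}
The set $N(\Pi)$ is a group containing~$V$. It has a totally disconnected locally compact group topology in which $O(\Pi)$ is a compact open subgroup.
\end{lemma}

\begin{proof}
Let $u\in N(\Pi)$. There is a level $\{B_1,\dots,B_r\}$, say level $m\geq1$, such that $u$ carries each $\T_{B_i}$ onto a tree~$\T_{B_i'}$ with all of its patterns in~$\Pi$. The~$B_i'$ partition~$\C$, so all but finitely many members of~$\T$ lie in one of them. It follows that $N(\Pi)$ is a group, and it contains~$V$ since $\Pi$ contains the identity patterns.

Let $g\in O(\Pi)$ fix every member of level at most $m+d$. Then $g^u$ preserves each~$\T_{B_i'}$, has all its patterns there in~$\Pi$, and fixes the members at most~$d$ levels below~$B_i'$. Every member outside these trees is a union of sets~$B_i'$, so $g^u$ fixes it and has the identity pattern there. Thus conjugation by~$u$ maps an open subgroup of $O(\Pi)$ continuously into $O(\Pi)$. The open subgroups of $O(\Pi)$ therefore form a basis at the identity for a group topology on $N(\Pi)$.
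\end{proof}

We define $V(\Pi)$ to be the closure of~$V$ in $N(\Pi)$.

\begin{example}
Take $\W=\{0\C,1\C\}$, so that $\T$ is the tree of cones, and take $d=1$. If $\Pi$ contains all patterns, then $V(\Pi)=N(\Pi)$ is Neretin's group. If $\Pi$ contains only the identity patterns, then $V(\Pi)$ is the discrete group~$V$.
\end{example}

\subsection{The patterns of a commensurated subgroup}

\begin{prop}\label{prop:patterns}
Let $\Lambda$ be a commensurated subgroup of~$V$ that preserves a hierarchy, and let $U$ be its closure in $\Homeo$. There is a pattern system~$\Pi$ such that $U\leq N(\Pi)$ and $U\cap O(\Pi)$ is open in both $U$ and $O(\Pi)$.
\end{prop}

\begin{proof}
Let $\T$ be the hierarchy. The group~$U$ is compact and preserves~$\T$. Write $U(B)$ for the subgroup of~$U$ supported in~$B$. For $B\in\T\setminus\{\C\}$, put
\[
\Sigma(B)=\set{\sigma(u,B)}{u\in U},\qquad R(B)=\set{\sigma(u,B)}{u\in U(B)}.
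\]
Then $R(B)$ is a compact group, and
\begin{equation}\label{eq:sigma}
\sigma(u,B)\,\Sigma(B^u)=\Sigma(B)\qquad\text{for all }u\in U.
\end{equation}

\emph{Step 1: $\Sigma(B)$ is covered by finitely many sets $R(B)\sigma$.} Taking closures in Theorem~\ref{thm:branch} gives $U\approx\prod_{|\alpha|=j}U_\alpha$ for every~$j$. Choose~$j$ so that $B$ is a union of cones of length~$j$. Restricting to~$B$ and extending by the identity is an endomorphism of this product. So the elements of some subgroup of finite index in~$U$ preserve~$B$ and agree on~$B$ with elements of~$U(B)$. The assertion follows.

\emph{Step 2: there are finitely many types.} Let $g\in V$. The double coset $\Lambda g\Lambda$ is a finite union of cosets~$\Lambda g_i$, and taking closures gives $UgU=\bigcup_iUg_i$. Suppose that the level of~$B$ is so large that $g$ and all the~$g_i$ have identity states throughout that level. If $u\in U$ and $gu=u'g_i$ with $u'\in U$, then
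\[
\sigma(u,B^g)=\sigma(gu,B)=\sigma(u',B).
\]
Hence $\Sigma(B^g)\subseteq\Sigma(B)$. Using $g^{-1}$ as well, we have equality for all but finitely many~$B$.

The compact groups $U$ and $gUg^{-1}$ are commensurable, so their intersection is open in both. They therefore contain the same elements supported in~$B$ once $h(B)$ is large. This gives $U(B)^g=U(B^g)$, and so $R(B^g)=R(B)$, for all but finitely many~$B$.

Thus the function $B\mapsto(\Sigma(B),R(B))$, extended by a constant to the other clopen sets, is almost invariant. By Lemma~\ref{lem:types}, there is~$n$, no smaller than the order of~$\T$, such that
\begin{equation}\label{eq:types}
\Sigma(\gamma X)=\Sigma(X)\quad\text{and}\quad R(\gamma X)=R(X)
\end{equation}
for all $\gamma\in\Omega$ and all $X\in\T$ with $h(X)\geq n$. Let $\T'\subseteq\T$ be the corresponding hierarchy of order~$n$, and let $\W'$ be its set of shapes. The notation~$\sigma$ continues to refer to~$\T$, and we speak of $\T'$-states otherwise. If $u$ has $\T'$-state~$\tau$ at $B=\gamma X$, where $X\in\W'$, then $\sigma(u,B)=\sigma(\tau,X)$.

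\emph{Step 3: the definition of~$\Pi$.} For $X,X'\in\W'$, call an isomorphism $\tau\colon\T_X\to\T_{X'}$ \emph{admissible} if
\[
\sigma(\tau,X)\,\Sigma(X')=\Sigma(X).
\]
The admissible isomorphisms form a groupoid. By \eqref{eq:sigma} and~\eqref{eq:types}, the $\T'$-state of $u\in U$ at~$B$ is admissible whenever $B$ and~$B^u$ lie in $\T'\setminus\{\C\}$.

Since $\Sigma(X)$ contains the identity, the map $\tau\mapsto\sigma(\tau,X)$ identifies the admissible automorphisms of~$\T_X$ with a group lying between $R(X)$ and $\Sigma(X)$. By Step~1, the compact subgroup $R(X)$ has finite index in this group, so it is open. As $\W'$ is finite, we can choose $d\geq1$ with the following property, in which we also use~\eqref{eq:types}.
\begin{quote}
$(\ast)$ Let $X\in\W'$, and let $\tau$ be an admissible automorphism of~$\T_X$ that fixes the members at most $d-1$ levels below~$X$. Then, for every $B=\gamma X$, some element of $U(B)$ has $\T'$-state~$\tau$ at~$B$.
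\end{quote}
Let $\Pi$ be the set of patterns of admissible isomorphisms, for the hierarchy~$\T'$ and the integer~$d$. Then $U\leq N(\Pi)$. The group $U'=U\cap O(\Pi)$ is the stabilizer of~$\T'$ in~$U$. It is open in~$U$, because $\T\setminus\T'$ is finite.

\emph{Step 4: $U'$ is open in $O(\Pi)$.} Levels now refer to~$\T'$. Let $j\geq1$, and suppose that $g\in O(\Pi)$ fixes every member of level at most $j+d-1$. At each member~$B$ of level~$j$, the pattern of~$g$ is that of an admissible automorphism to which $(\ast)$ applies. So some $u_B\in U(B)$ agrees with~$g$ on the members of level at most $j+d$ inside~$B$. The product~$u$ of these elements lies in~$U'$, and $gu^{-1}\in O(\Pi)$ fixes every member of level at most $j+d$.

Starting with $j=1$ and repeating, we see that every element of $O(\Pi)$ that fixes the members of level at most~$d$ is a limit of elements of~$U'$. Since $U'$ is closed, it contains all such elements.
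\end{proof}

\subsection{Proof of the classification}

The last ingredient is the usual double commutator argument.

\begin{lemma}\label{lem:normal}
Let $L$ be a completion of~$V$, and let $\rho\colon L\to\Homeo$ be a continuous homomorphism that is the identity on~$V$. Then every proper closed normal subgroup of~$L$ lies in $\ker\rho$.
\end{lemma}

\begin{proof}
Let $M$ be a closed normal subgroup containing an element~$m$ with $\rho(m)\neq1$. Choose a cone~$X$ disjoint from $X^{\rho(m)}$. Every $v\in V$ sufficiently close to~$m$ has $X^v=X^{\rho(m)}$, so $V(X)^v$ commutes with $V(X)$. By continuity, $V(X)^m$ commutes with $V(X)$. For $a,b\in V(X)$, the subgroup~$M$ contains $c=a^{-1}a^m$, and hence it contains $c^bc^{-1}=(a^{-1})^ba$. Since $V(X)$ is not abelian, $M\cap V\neq1$. As $V$ is simple and dense, $M=L$.
\end{proof}

\begin{thm}\label{thm:simple}
Every group~$V(\Pi)$ is topologically simple. Every non-discrete completion of~$V$ has a largest proper closed normal subgroup, and the quotient by it is equivalent to a non-discrete group~$V(\Pi)$. Hence the topologically simple locally compact groups containing~$V$ as a dense subgroup are, up to equivalence, precisely the groups~$V(\Pi)$, and there are countably many of them.
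\end{thm}

\begin{proof}
The first statement is Lemma~\ref{lem:normal} for the inclusion of $V(\Pi)$ in $\Homeo$.

Let $L$ be a non-discrete completion, let $O$ be a compact open subgroup, and put $\Lambda=V\cap O$. This subgroup is commensurated. It is dense in~$O$ and so is infinite, and it is proper because $V$ is not residually finite. The conjugates of~$\Lambda$ are open in the topology that $V$ inherits from~$L$. So Proposition~\ref{prop:orbits} says that the inclusion $V\to\Homeo$ is continuous for this topology. Since $\Homeo$ is Polish, the inclusion extends to a continuous homomorphism $\rho\colon L\to\Homeo$. By Lemma~\ref{lem:normal}, $\ker\rho$ is the largest proper closed normal subgroup of~$L$.

By Theorem~\ref{thm:hierarchy} and the continuity of~$\rho$, we may shrink~$O$ so that $\Lambda$ preserves a hierarchy. The closure of~$\Lambda$ in $\Homeo$ is the infinite group $U=\rho(O)$. Since $L=VO$, we have $\rho(L)=VU$. Let $\Pi$ be given by Proposition~\ref{prop:patterns}. Then $U$ is a compact open subgroup of $N(\Pi)$, with its original topology. Hence $VU$ is an open, and therefore closed, subgroup of $N(\Pi)$ in which $V$ is dense. That is, $VU=V(\Pi)$. The map $\rho\colon L\to V(\Pi)$ is continuous and open, since its restriction $O\to U$ is a continuous surjection of compact groups. So $L/\ker\rho$ is equivalent to $V(\Pi)$.

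Finally, a topologically simple locally compact group is either connected or totally disconnected. If it is connected and contains~$V$, then it is a Lie group by the Gleason--Yamabe theorem, and it has trivial centre, so it is linear. This is impossible, as finitely generated linear groups are residually finite. If it is discrete and $V$ is dense in it, then it equals~$V$, which is itself of the form $V(\Pi)$. The remaining case has just been dealt with, and there are countably many pattern systems.
\end{proof}

\section{Uncountably many commensurability classes}

The types in Proposition~\ref{prop:patterns} describe the closure of a commensurated subgroup. We now show that the subgroup itself can depend on an infinite type system.

Let $\Gamma$ consist of~$\varepsilon$ and the addresses that end in~$1$. Every address is uniquely of the form $\gamma0^n$ with $\gamma\in\Gamma$, and we give it type~$n$. The children of an address of type~$n$ have types $n+1$ and~$0$, so this is an infinite type system. We shall build a subgroup from each function on its types.

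Put $p=00101$ and $q=00111$. No proper non-empty suffix of either word is a prefix of either word. So the occurrences of $p$ and~$q$ in any word are pairwise disjoint. \emph{Switching} an occurrence, that is, replacing $p$ by~$q$ or $q$ by~$p$, does not change the set of positions at which occurrences begin.

Let $\ell\colon\Omega\to\mathbb F_2$ be finitely supported. In a finite or infinite word, switch each occurrence that directly follows a prefix~$\alpha$ with $\ell(\alpha)=1$. The original word can be recovered from left to right. So this rule defines an element~$g$ of~$V$, together with a length-preserving permutation $\alpha\mapsto\alpha\cdot g$ of~$\Omega$. The function $\ell=\ell_g$ is determined by~$g$. These elements form a group~$K$, with
\[
\ell_{gh}(\alpha)=\ell_g(\alpha)+\ell_h(\alpha\cdot g).
\]
The subgroup $K_0\times K_1$ is defined by the equation $\ell_g(\varepsilon)=0$, so it has index~$2$ in~$K$. Since $p$ and~$q$ both end in~$1$, the group~$K$ preserves types: for $\gamma\in\Gamma$ we have $\gamma\cdot g\in\Gamma$ and $(\gamma0^n)\cdot g=(\gamma\cdot g)0^n$.

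For a function $\chi\colon\{0,1,2,\dots\}\to\mathbb F_2$, define
\[
c^\chi_g(\gamma)=\sum_{n\geq0}\chi(n)\,\ell_g(\gamma0^n)\qquad(g\in K,\ \gamma\in\Gamma).
\]
Then
\begin{equation}\label{eq:cocycle}
c^\chi_{gh}(\gamma)=c^\chi_g(\gamma)+c^\chi_h(\gamma\cdot g).
\end{equation}
Hence $\Lambda^\chi=\set{g\in K}{c^\chi_g=0}$ is a subgroup of~$K$.

\begin{lemma}\label{lem:chi}
Each group $\Lambda^\chi$ is commensurated in~$V$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda^\chi$ and $c=c^\chi$. Let $M$ consist of the elements $g\in K$ with $c_g(\gamma)=0$ for all $\gamma\neq\varepsilon$. By~\eqref{eq:cocycle}, $M$ is a subgroup and $g\mapsto c_g(\varepsilon)$ is a homomorphism. So $\Lambda$ has index at most~$2$ in~$M$.

The non-empty words of~$\Gamma$ are the words $0\gamma$ with $\gamma\in\Gamma\setminus\{\varepsilon\}$ and the words $1\gamma$ with $\gamma\in\Gamma$. If $g=x_0y_1$ with $x,y\in K$, then in these two cases $c_g(0\gamma)=c_x(\gamma)$ and $c_g(1\gamma)=c_y(\gamma)$. Therefore $M\cap(K_0\times K_1)=M_0\times\Lambda_1$. It follows that
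\[
\Lambda\approx M\approx M_0\times\Lambda_1\approx\Lambda_0\times\Lambda_1,
\]
and Theorem~\ref{thm:branch} applies.
\end{proof}

\begin{thm}\label{thm:many}
The group~$V$ has continuum many pairwise non-commensurable commensurated subgroups. Consequently it has continuum many pairwise inequivalent completions.
\end{thm}

\begin{proof}
Let $\chi$ and~$\psi$ be distinct non-zero functions. They are linearly independent over~$\mathbb F_2$, so there is a finite set~$I$ with $\sum_{n\in I}\chi(n)=0$ and $\sum_{n\in I}\psi(n)=1$. For $\gamma\in\Gamma$, let $g(\gamma)\in K$ correspond to the indicator function of $\set{\gamma0^n}{n\in I}$. Then $g(\gamma)\in\Lambda^\chi$, while $c^\psi_{g(\gamma)}$ is the indicator function of~$\{\gamma\}$. By~\eqref{eq:cocycle}, the function $c^\psi_g$ depends only on the coset $g\Lambda^\psi$. So $\Lambda^\chi$ meets infinitely many cosets of~$\Lambda^\psi$, and the two groups are not commensurable. With Lemma~\ref{lem:chi}, this proves the first statement.

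The closure of~$V$ in the symmetric group on $\Lambda^\chi\backslash V$ is a completion, and it has a compact open subgroup that meets~$V$ in~$\Lambda^\chi$. Any two compact open subgroups of one group are commensurable, so these completions are pairwise inequivalent.
\end{proof}

\section{Questions}\label{sec:questions}

Theorem~\ref{thm:simple} identifies the simple quotient of every completion of~$V$, but it does not describe the kernel. By Theorem~\ref{thm:many}, some simple completion is the quotient of continuum many inequivalent completions.

\begin{qu}
Which groups occur as the largest proper closed normal subgroup of a completion of~$V$?
\end{qu}

Different pattern systems can define the same group, so the list in Theorem~\ref{thm:simple} contains repetitions.

\begin{qu}
Is there an algorithm that decides whether two groups $V(\Pi)$ and $V(\Pi')$ are isomorphic?
\end{qu}

Our arguments use the fact that every cone is a copy of the whole space. We have not treated the other groups considered in~\cite{Led20}.

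\begin{qu}
Does the analogue of Theorem~\ref{thm:simple} hold for the derived subgroup of the topological full group of every irreducible one-sided shift of finite type?
\end{qu}

\end{document}
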